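\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbf{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\aas}{\textsf{a.a.s.}\xspace}

\begin{document}

\title{On the algorithmic threshold for colouring a random hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For fixed $k$ and large $r$, typical $k$-colourings of a random $r$-uniform hypergraph freeze at about $k^{r-1}(\ln r)/r$ edges per vertex, and this density has been the expected limit of efficient algorithms. We give a near-linear time algorithm which exceeds it by a constant factor, for every $k\geq2$. For random $r$-SAT we prove that the corresponding prediction is exact for low-degree polynomials: they fail, as do all stable algorithms, above $(1+o_r(1))2^r(\ln r)/r$ clauses per variable. This replaces the constant $4.911$ of Bresler and Huang by the optimal constant~$1$. Above the same density, every cluster of satisfying assignments has small diameter.
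\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G$ be a random $r$-uniform hypergraph with $n$ vertices and $cn$ edges. We ask how large $c$ can be if a $k$-colouring of $G$ is to be found efficiently. Here $k$, $r$ and $c$ do not depend on $n$, and $r$ is large compared with $k$.

The existence of colourings is well understood. Dyer, Frieze and Greenhill~\cite{DFG}, extending work of Achlioptas and Naor~\cite{AN} and of Achlioptas and Moore~\cite{AM}, showed that they disappear at $c=(k^{r-1}-O(1))\ln k$. Recently Zakharov~\cite{Zak} proved that this threshold converges when $k=2$, and Achlioptas and Vorobyev~\cite{AV} determined the threshold of the related problem $r$-SAT. Algorithms lag far behind. For example, the $2$-colouring algorithm of Achlioptas, Kim, Krivelevich and Tetali~\cite{AKKT} requires $c=O(2^r/r)$.

The usual explanation for the gap is a change in the geometry of the solutions at about
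\[ s_{r,k}\,=\,\frac{k^{r-1}\ln r}{r}. \]
Achlioptas and Coja-Oghlan~\cite{AC} proved that above $(1+o_r(1))s_{r,2}$ almost all $2$-colourings are \emph{shattered} into exponentially many well-separated regions. They proved the same for $r$-SAT above $(1+o_r(1))2^r(\ln r)/r$, and for graph colouring, and they proposed shattering as the barrier to algorithms in all three problems. Above $(1+o_r(1))s_{r,k}$, a typical $k$-colouring also has linearly many frozen vertices~\cite{MR,AG}; see~\cite{GDSZ} for the predictions of statistical physics. Heuristics are observed to pass such transitions when $r$ is small. For large $r$, however, the biased measures on $2$-colourings studied by Budzynski and Semerjian~\cite{BS} move the transition only in lower order terms.

For $r$-SAT, Coja-Oghlan's algorithm \texttt{Fix}~\cite{Coj} succeeds up to $(1-o_r(1))2^r(\ln r)/r$. Bresler and Huang~\cite{BH} showed that low-degree polynomials find approximate solutions up to this density, and that they fail above $4.911\ldots$ times it. They left open the closing of this gap. Huang and Sellke~\cite{HS} extended the lower bound to degree $o(n)$, and \cite{HLY} has a recent account of the problem. Earlier, Gamarnik and Sudan~\cite{GS} had ruled out sequential local algorithms for not-all-equal satisfiability (NAE-SAT) at about $s_{r,2}\ln r$. In the opposite regime, with $r$ fixed and $k$ large, the barrier is known to be sharp for local and low-degree algorithms, through the independent set problem~\cite{RV,Wein,DW}. It is attained there even for deterministic uncrowded hypergraphs~\cite{DMV}.

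We show that the proposed barrier is false for hypergraph colouring, and that it is exact for $r$-SAT within a large class of algorithms.

\subsection{Hypergraphs and formulas}\label{sec:models}

Write $[n]=\{1,\ldots,n\}$ and $m=\lfloor cn\rfloor$. As in~\cite{DFG}, a hypergraph $G\in\calG^*(n,r,cn)$ is a list of $m$ independent edges, each uniform in $[n]^r$. The coordinates of an edge are its \emph{entries}. A \emph{$k$-colouring} is a map $[n]\to[k]$ under which no edge is monochromatic. An event holds \aas if its probability tends to $1$ as $n\to\infty$. By~\cite[Lemma 1.1]{DFG}, $G$ is simple with probability bounded away from zero. So an event which holds \aas in this model also holds \aas for a uniformly random simple hypergraph with $m$ edges, listed in random order.

A random formula is a list of $m$ independent clauses, each consisting of $r$ independent uniform literals on $n$ variables. In $r$-SAT a clause is violated if all its literals are false. In NAE-SAT it is violated if all its literals have the same value. We use the word \emph{constraint} for an edge or a clause, and \emph{instance} for a list of constraints.

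The notation $o_r(1)$ denotes a quantity which tends to $0$ as $r\to\infty$, where $n$ is always large in terms of $r$. The notation $o(\cdot)$ refers to $n\to\infty$ with $r$ fixed.

\subsection{Stable algorithms}\label{sec:stable}

An algorithm maps an instance $\Phi$, and independent random bits $\omega$, to an assignment $A(\Phi,\omega)$ of colours or truth values. Let $\Phi'$ be obtained from $\Phi$ by resampling \emph{one} uniformly chosen constraint. We call $A$ \emph{stable} if the Hamming distance between $A(\Phi,\omega)$ and $A(\Phi',\omega)$, divided by $n$, tends to $0$ in probability. This is a form of the average sensitivity of Varma and Yoshida~\cite{VY}, and it places no limit on running time. Local algorithms of bounded radius are stable. So are polynomials of degree $o(n)$, as we see in Corollary~\ref{cor:poly}.

\subsection{Colouring and satisfiability}\label{sec:results}

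Our main result on colouring is the following.

\begin{theorem}\label{thm:col}
For each $k\geq2$ there is a constant $\gamma_k\geq2(\pi^2/32)^{1/k}>1$, defined in~\eqref{eq:gammak}, with the following property. Let $0<\gamma<\gamma_k$, let $r$ be large in terms of $k$ and $\gamma$, and let $G\in\calG^*(n,r,cn)$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $c\leq\gamma s_{r,k}$, then there is a stable algorithm which \aas finds a $k$-colouring of $G$ in time $O(n\ln n)$.
\item If $c\geq50s_{r,k}$, then every stable algorithm \aas fails to find a $k$-colouring of $G$.
\end{enumerate}
\end{theorem}

In particular $\gamma_2\geq\pi/\sqrt8>1.11$, and $\liminf_k\gamma_k\geq2$. As far as we know, this is the first efficient algorithm to pass the shattering threshold by a constant factor, asymptotically, in any of the three problems of~\cite{AC}. With random signs, stable algorithms can make no such gain.

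\begin{theorem}\label{thm:sat}
For each $\gamma>1$ there is $\delta>0$ such that the following holds for all large $r$. Let $\Phi$ be a random $r$-SAT formula with $c\geq\gamma2^r(\ln r)/r$, or a random NAE-SAT formula with $c\geq\gamma s_{r,2}$. Call an assignment \emph{good} if it violates at most $\delta n(\ln r)/r$ clauses.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item The output of any stable algorithm is \aas at Hamming distance more than $\delta n/r$ from every good assignment.
\item The following holds \aas If two good assignments are joined by a sequence of good assignments, each step changing at most $\delta n/r$ variables, then their Hamming distance is at most $n/(\delta\ln r)$.
\end{enumerate}
\end{theorem}

Part~(b) applies to every cluster of solutions. The shattering theorem of~\cite{AC} allows exceptional clusters, and the method of forbidden pairwise distances, which excludes them, needs $c$ of order $2^r$; see~\cite{ACR}. Together, the two theorems show that hypergraph $2$-colouring and NAE-SAT, which are often treated as interchangeable, have different thresholds for stable algorithms.

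Say that a map $f$ from formulas to $\mathbb{R}^n$ has \emph{degree at most $\Delta$} if it is a sum of maps each depending on at most $\Delta$ positions in the list of clauses. This includes the polynomials of degree $\Delta$ in~\cite{BH}. We write assignments as elements of $\{-1,1\}^n$.

\begin{corollary}\label{cor:poly}
In the setting of Theorem~\ref{thm:sat}, let $f$ have degree $o(n)$ and satisfy $\E\|f(\Phi)\|_2^2=O(n)$. Then \aas there is no good assignment $x$ with $x_vf_v(\Phi)\geq1$ for all but $\delta n/r$ variables~$v$.
\end{corollary}

\begin{proof}
The Hoeffding decomposition gives $\E\|f(\Phi)-f(\Phi')\|_2^2\leq2(\Delta/m)\E\|f(\Phi)\|_2^2=o(n)$. Take independent $\omega_v$, uniform in $(-1,1)$, and output the sign of $f_v-\omega_v$ at each $v$. The expected Hamming distance between the outputs on $\Phi$ and $\Phi'$ is at most $\frac12\E\|f(\Phi)-f(\Phi')\|_1=o(n)$, so this algorithm is stable. Its output agrees with $x_v$ whenever $x_vf_v\geq1$. Now apply Theorem~\ref{thm:sat}(a).
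\end{proof}

The positive results of~\cite{Coj,BH} show that, for $r$-SAT, the condition $\gamma>1$ is best possible.

\begin{remark}
We do not determine the best constant in Theorem~\ref{thm:col}, and we have not tried to reduce the number $50$. Rough numerical integration, which is not used in any proof, suggests that $\gamma_2\approx1.3$ and that $\gamma_k$ tends to about $3.1$. Our lower bounds say nothing about unstable algorithms.
\end{remark}

Section~\ref{sec:alg} proves Theorem~\ref{thm:col}(a). Section~\ref{sec:first}, which can be read independently, proves the remaining statements. Three routine lemmas are left to the appendix.

\section{The algorithm}\label{sec:alg}

\subsection{Outline of the strategy}\label{sec:outline}

Put $\ell=\ln r$ and $u=n/(kr)$, and suppose for the moment that $c=\gamma s_{r,k}$. Consider a set of $n/k+xu$ vertices. The number of edges which a further vertex forms with this set is roughly Poisson with mean $\gamma e^x\ell$. Call $\gamma e^x$ the \emph{load} of the set. The loads of the $k$ classes of a partition have product $\gamma^k$.

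To change $x$ by $1$ we move only $u$ vertices, so we can require them to have any property whose probability is well above $1/r$. A vertex can join a set of load $M$ without creating an edge with probability about $r^{-M}$. So an independent set can be \emph{grown} to load $1$, which accounts for the density $s_{r,k}$.

An independent set can also be made by \emph{shrinking}. If the edges inside a set have average degree $Y\ell$, then about a fraction $r^{-I(z,Y)}$ of its vertices have degree $z\ell$, where
\[ I(z,Y)\,=\,z\ln(z/Y)-z+Y. \]
Removing such vertices, as in the greedy covering algorithm~\cite{Lov}, reduces $Y$ at rate $z$. The point is that $Y$ reaches zero while the load is still above $1$. We therefore shrink $k-1$ classes, and use the removed vertices to grow the last class. A vertex which is moved must have both properties, so the two exponents must sum to less than $1$. The resulting colouring is unbalanced by $\Theta(n/r)$ vertices. There is no analogue for formulas, since every assignment makes exactly half the literals false.

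For continuous $b:[0,\infty)\to[0,1]$, a \emph{schedule} for $b$ is a continuously differentiable function $Y$ on $[0,\infty)$ such that $Y(0)=0$ and, for $y>0$,
\[ Y'(y)\,\geq\,Y(y)\,>\,0,\qquad I(Y'(y),Y(y))\,\leq\,b(y). \]
Then $e^{-y}Y(y)$ is nondecreasing. Let $\Theta(b)$ be the supremum of its limit over all schedules for $b$. Put $b_a(y)=1$ for $1\leq a\leq k-2$, put $b_{k-1}(y)=1-e^{-y}$, and define
\begin{equation}\label{eq:gammak}
\gamma_k\,=\,\Big(\prod_{a=1}^{k-1}\Theta(b_a)\Big)^{1/k}.
\end{equation}

\begin{lemma}\label{lem:theta}
We have $\Theta(1)\geq2$ and $\Theta(1-e^{-y})\geq\pi^2/8$. Hence $\gamma_k\geq2(\pi^2/32)^{1/k}$.
\end{lemma}

\begin{proof}
For $z\geq Y$ we have $I(z,Y)\leq(z-Y)^2/(2Y)$, since $\partial^2I/\partial z^2=1/z$. The function
\[ Y(y)\,=\,\frac{e^y}{2}\Big(\int_0^ye^{-s/2}\sqrt{b(s)}\,\mathrm{d}s\Big)^2 \]
satisfies $Y'=Y+\sqrt{2bY}$, so it is a schedule for $b$. As $y\to\infty$, the integral tends to $2$ if $b=1$. If $b(s)=1-e^{-s}$, it tends to $2\int_0^1\sqrt{1-t^2}\,\mathrm{d}t=\pi/2$.
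\end{proof}

\subsection{The three phases}\label{sec:phases}

Let $\gamma<\gamma_k$ and $c\leq\gamma s_{r,k}$. As $I$ is homogeneous of degree one, we can fix $\eps\in(0,1/3)$, schedules $Y_a$ for $(1-3\eps)b_a$, and positive numbers $M_1,\ldots,M_k$, such that
\[ M_a<\lim_{y\to\infty}e^{-y}Y_a(y)\quad(a<k),\qquad M_k=1-3\eps,\qquad\prod_{a=1}^kM_a=\gamma^k. \]
These choices do not depend on $r$. Put $x_a=\ln(M_a/\gamma)$, so that $\sum_ax_a=0$. Also put $L=10\ell$ and $\theta=\ell^{-2}$. Define $y_a$ by $Y_a(y_a)=\ell^{-2}$, and note that $y_a=o_r(1)$. Choose a step $h=h(a,r)$, dividing $L-y_a$, so small that
\begin{equation}\label{eq:h}
I\Big(\frac{Y_a(y+h)-Y_a(y)}{h},\,Y_a(y)\Big)\,\leq\,(1-3\eps)b_a(y)+\frac\eps2\qquad(y_a\leq y\leq L).
\end{equation}

We start from a fixed partition in which colour $a<k$ has $n/k+(x_a+(1+\theta)L)u$ vertices, and colour $k$ has the rest. Rounding of these sizes is immaterial. Let $T_a$ be a fixed set of $\lfloor r^{-\eps}n\rfloor$ vertices of colour $a$, for $a<k$, and let $T=\bigcup_{a<k}T_a$.

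Later some vertices will be made \emph{blank}, meaning that their colour is left undecided. At any time, $V_b$ is the set of vertices which have colour $b$ or are blank. An edge is \emph{$b$-threatened} if all its entries lie in $V_b$. It is \emph{covered} if at least $r/2$ of its entries are blank. Edges are also marked as \emph{seen} or \emph{unseen}. Initially the seen edges are the monochromatic ones. There are three operations.
\begin{itemize}[itemsep=0pt]
\item To \emph{test} a vertex $v\in T$, mark as seen all unseen edges which contain $v$ and have all entries in $V_k\cup\{v\}$. If there are none, \emph{move} $v$, that is, give it colour $k$. No vertex is tested twice.
\item To \emph{blank} a vertex $v$ of colour $a$, make it blank and create a \emph{task} $(v,b)$ for each $b\neq a$.
\item To \emph{cover} an edge, blank all its non-blank entries outside $T$.
\end{itemize}

\paragraph{Phase 1.}
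An edge is \emph{live} if it was initially monochromatic and none of its vertices has moved. We treat the colours $a=1,\ldots,k-1$ in turn, writing $\Lambda$ for the current number of live edges of colour $a$. To \emph{scan with threshold $t$} means to take the next vertex of $T_a$, in increasing order, and to test it if it lies in at least $t$ live edges. For $y=L-h,L-2h,\ldots,y_a$, do the following.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item While $\Lambda>u\ell Y_a(y)$, scan with threshold $\ell\,(Y_a(y+h)-Y_a(y))/((1+\theta)h)$.
\item Scan with threshold $0$ until exactly $\lceil(1+\theta)hu\rceil$ moves have been made for this value of $y$.
\end{enumerate}
Then finish colour $a$ as follows.
\begin{enumerate}[label=(\roman*),start=3]
\item While $\Lambda>nr^{-10}$, scan with threshold $1$.
\end{enumerate}
If $\Lambda\leq u\ell Y_a(L)$ at the start, then step (i) never makes more than $\lceil(1+\theta)hu\rceil$ moves. Step (iii) makes at most $u\ell Y_a(y_a)=u/\ell$ moves.

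\paragraph{Phase 2.}
Call an edge \emph{heavy} if more than $r/2$ of its entries lie in $T$. Let $Z$ be the set of vertices in heavy edges. Blank all vertices of $Z$. Cover all edges which meet $Z$, and all live edges, marking them as seen. The tasks created so far form generation $0$, and tasks created by generation $i$ form generation $i+1$. Perform the generations in order, taking the tasks in each by increasing $v$.

To perform $(v,b)$, go through the unseen edges in order. Whenever one contains $v$ and is $b$-threatened, mark it as seen and \emph{serve} it. To serve $e$, test its untested non-blank vertices in $T$, one at a time, until one moves. If none moves, cover $e$.

\paragraph{Phase 3.}
Start with the set of all covered edges, and proceed in rounds. In each round, every remaining edge with two blank vertices which lie in no other remaining edge gives two such vertices the colours $1$ and $2$, and is removed. When no edges remain, give all other blank vertices colour~$1$.

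\medskip
The idea of leaving a few vertices undecided, and finishing with a system of distinct representatives, is taken from \texttt{Fix}~\cite{Coj}. The algorithm gives up, and returns the initial partition, as soon as one of the following occurs.
\begin{enumerate}[label=(F\arabic*),itemsep=0pt]
\item Initially there are more than $u\ell Y_a(L)$ live edges of some colour $a<k$, or more than $nr^{-10}$ of colour $k$.
\item More than $nr^{-12}$ initially monochromatic edges have over $\theta r/4$ entries already scanned.
\item More than a tenth of some $T_a$ has been scanned.
\item More than $nr^{-10}$ edges are heavy, or more than $nr^{-10}$ edges meet $Z$.
\item More than $nr^{-5}$ tasks have been created, or more than $nr^{-4}$ edges served.
\item A round of Phase 3 removes less than a fifth of the remaining edges.
\end{enumerate}
Each vertex is involved in at most $k$ tests and tasks, and each of these looks only at the edges containing it. So the running time, including the sorting of tasks, is $O(n\ln n)$.

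\begin{lemma}\label{lem:correct}
If the algorithm does not give up, it returns a $k$-colouring.
\end{lemma}

\begin{proof}
Call an edge \emph{protected} if, for some $b$, all its entries outside $T$ lie in $V_b$, and it has a tested non-blank entry whose colour is not $b$. An edge of colour $a$ which ceases to be live is protected, with $b=a$. An edge seen during a test is protected, with $b=k$. A served edge becomes protected or covered. A tested vertex never changes again unless it lies in $Z$, in which case all its edges are covered at the start of Phase~2. Vertices outside $T$ never move. So after Phase~2 every seen edge is protected or covered.

A protected edge which is not covered is not heavy. It therefore has a non-blank entry outside $T$, and so has two non-blank entries of different colours. Each covered edge receives two different colours in Phase~3, on vertices which no other edge recolours.

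Finally, suppose that an edge $e$ is unseen and $b$-threatened after Phase~2. It was not monochromatic initially, so consider the last time it became $b$-threatened. This was not caused by a move, since the test would have seen $e$. So it was caused by blanking a vertex $v$ of $e$, and then the task $(v,b)$ would have seen $e$. Thus no unseen edge is threatened, and none can become monochromatic in Phase~3.
\end{proof}

\subsection{Exposing the edges}\label{sec:expose}

We first record the sizes of the classes before the algorithm gives up. Constants in $O(\cdot)$ do not depend on $r$ unless we say otherwise. While Phase~1 treats colour $a$ and value $y$, with $y=0$ in step (iii),
\begin{equation}\label{eq:size1}
|V_k|\,\leq\,n/k+\big(x_k-y-(k-1-a)L+o_r(1)\big)u.
\end{equation}
Phase~2 blanks $O(nr^{-5})$ vertices and moves $O(nr^{-4})$, by (F5). So, throughout that phase,
\begin{equation}\label{eq:size2}
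|V_b|\,=\,n/k+(x_b+o_r(1))u\qquad(b\in[k]).
\end{equation}

We reveal $G$ only as required. In Phase~1, for an initially monochromatic edge, we reveal its colour and the positions of the scanned vertices in it. Its other entries are then independent and uniform among the unscanned vertices of that initial colour. These edges are revealed fully when Phase~2 begins. Any other edge is revealed fully when it becomes seen. Until then we only ask whether it belongs to various subsets of $[n]^r$, each determined by the history.

\begin{lemma}\label{lem:expose}
Condition on the history at any time before the algorithm gives up. The unseen edges are independent of each other and of the hidden entries of the seen edges. Each equals any given tuple with probability at most $(1+o_r(1))n^{-r}$.

Suppose that $|V_b|\leq n/k+xu$, where $|x|=O(\ell)$, and let $v$ be a vertex. The number of unseen edges which contain $v$ and have all entries in $V_b\cup\{v\}$ has mean at most $(1+o_r(1))\gamma e^x\ell$. It is zero with probability at least $\exp(-(1+o_r(1))\gamma e^x\ell)$.
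\end{lemma}

\begin{proof}
The history imposes a separate condition on each edge. An unseen edge is uniform outside the union of the sets about which it has been asked, so we bound the measure of this union. The initially monochromatic tuples have measure $k^{-r}r^{O(1)}$. The heavy tuples have measure at most $2^r(kr^{-\eps})^{r/2}$, and those meeting $Z$ have measure at most $r^{-8}$, by (F4). The set used in a test or task has measure at most
\begin{equation}\label{eq:region}
\frac rn\Big(\frac{|V_b|+1}{n}\Big)^{r-1}\,\leq\,(1+o_r(1))\,\frac{rk^{1-r}e^x}{n}.
\end{equation}
By~\eqref{eq:size1} and~\eqref{eq:size2} we may take $x=O(1)$ for these sets, and there are at most $kn$ of them. So the union has measure $o_r(1)$. The last two claims follow from~\eqref{eq:region} and $m\leq\gamma k^{r-1}\ell n/r$.
\end{proof}

\subsection{The first phase}\label{sec:phase1}

\begin{lemma}\label{lem:phase1}
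The events (F1)--(F3) \aas do not occur. Each scan results in a move with conditional probability bounded below by a positive function of $r$.
\end{lemma}

\begin{proof}
We have $mk^{-r}\leq\gamma u\ell$. So the expected initial number of live edges of colour $a<k$ is at most $(1+o_r(1))u\ell M_ae^L$, and for colour $k$ it is at most $u\ell e^{-L}$. These numbers are binomial, so (F1) \aas does not occur. A given initially monochromatic edge has more than $\theta r/4$ entries in $T$ with probability at most $(8ekr^{-\eps}/\theta)^{\theta r/4}\leq2^{-r/(4\ell^2)}$. Since there are \aas at most $r^{10}n$ such edges to consider, (F2) \aas does not occur.

Consider a scan of $v$ in step (i) or (iii), so that $\Lambda>nr^{-10}$. Since (F2) has not occurred, the live edges of colour $a$ have at least $(1-\theta/2)r\Lambda$ hidden entries. Each is uniform in a set which contains $v$ and has size at most $(1+O(\ell/r))n/k$. The number of live edges containing $v$ is a sum of independent indicators with means $O(1/n)$, for fixed $r$. It is therefore within total variation distance $o(1)$ of a Poisson variable with mean at least $\Lambda/((1+\theta)u)$.

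In step (i) this mean is at least $\ell Y_a(y)/(1+\theta)\geq1/(2\ell)$. By~\eqref{eq:h}, the homogeneity of $I$ and Lemma~\ref{app:poisson}, the vertex $v$ is tested with probability at least
\[ r^{-(1-3\eps)b_a(y)-\eps/2-o_r(1)}. \]
By~\eqref{eq:size1} and Lemma~\ref{lem:expose}, the test then results in a move with probability at least
\[ r^{-(1-3\eps)(1-b_a(y))-o_r(1)}. \]
Indeed, the load of $V_k$ is at most $(1+o_r(1))M_ke^{-y}$ if $a=k-1$, and is $o_r(1)$ if $a<k-1$. Hence a scan in step (i) or (ii) results in a move with probability at least $r^{-1+2\eps}$. In step (iii) the corresponding probability is at least $r^{-1+2\eps}\cdot r\Lambda/(2n)$.

Steps (i) and (ii) make at most $2Lu$ moves for colour $a$, and each move in step (iii) decreases $\Lambda$. So the number of scans is dominated by a sum of $O(n)$ independent geometric variables, whose means are bounded for fixed $r$. The sum has expectation at most
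\[ r^{1-2\eps}\Big(2Lu+\sum_{nr^{-10}<\Lambda\leq n}\frac{2n}{r\Lambda}\Big)\,=\,O(\ell r^{-2\eps}n). \]
By Chebyshev's inequality it is \aas less than $|T_a|/10$.
\end{proof}

\subsection{The second and third phases}\label{sec:phase2}

\begin{lemma}\label{lem:phase2}
The events (F4)--(F6) \aas do not occur. The expected number of tasks in generation $i$ is at most $2^{-i}n$.
\end{lemma}

\begin{proof}
Since $m=e^{O(r)}n$, there are \aas at most $e^{O(r)}r^{-\eps r/2}n$ heavy edges. Given these, the other edges meet $Z$ independently, each with probability at most $2r|Z|/n$. So \aas at most $e^{O(r)}r^{-\eps r/2}n$ edges meet $Z$. This deals with (F4).

Give a task $(v,b)$ weight $1$ if $b<k$, and weight $r^2$ if $b=k$. At most $(k+1)nr^{-10}$ edges are covered by the first steps of Phase~2, so generation $0$ has weight at most $nr^{-6}$. By~\eqref{eq:size2} and~\eqref{eq:region}, the number of edges served by a task is dominated by a binomial variable with mean $O(\ell)$. We claim that, given the history, a task creates expected weight at most half its own.

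If $b=k$, every vertex blanked by the task had colour $k$, and so creates only tasks of weight $1$. The expected weight created is $O(r\ell)\leq r^2/2$.

Suppose that $b<k$. Phase~2 makes $O(nr^{-3})$ tests. So, by (F3), at least a fraction $\frac34r^{-\eps}$ of $V_b$ consists of untested non-blank vertices of $T_b$. Among the tuples of $V_b^r$ containing $v$, the proportion with fewer than $r^{1-\eps}/4$ distinct such vertices is $\exp(-\Omega(r^{1-\eps}))$, by Chernoff's bound. By Lemma~\ref{lem:expose}, the task serves $O(\ell)\exp(-\Omega(r^{1-\eps}))$ edges of this kind in expectation. Each test results in a move with conditional probability at least $r^{-1+2\eps}$. So any other served edge has to be covered with probability at most $\exp(-r^\eps/4)$. Thus the task covers at most $r^{-4}$ edges in expectation. Each creates weight at most $2r^3$, which proves the claim.

The bound on generation $i$ follows. At most $n$ tasks are performed before the algorithm ends or gives up, and the weights they create have bounded conditional variances for fixed $r$. By Chebyshev's inequality for martingales, the total weight $w$ created \aas satisfies $w\leq nr^{-6}+w/2+o(n)$. Hence $w\leq3nr^{-6}$. In the same way, \aas $O(\ell nr^{-6})$ edges are served. So (F5) \aas does not occur.

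Finally, assume the conclusion of Lemma~\ref{app:expand}, and take any $t\leq n/r^2$ covered edges. At most $rt/5$ of their entries are vertices which occur more than once among them. So at least $t/5$ of the edges have fewer than $r/4$ such entries, and each of these edges has at least $r/4$ blank vertices of its own. There are only $O(nr^{-5})$ blank vertices, so $t=\lfloor n/r^2\rfloor$ is impossible. Hence there are fewer than $n/r^2$ covered edges, and the same count rules out (F6).
\end{proof}

\subsection{Stability}\label{sec:algstable}

The next lemma completes the proof of Theorem~\ref{thm:col}(a). In this subsection constants may depend on $r$.

\begin{lemma}
The algorithm is stable.
\end{lemma}

\begin{proof}
Let $G'$ be $G$ with one edge resampled. Neither run gives up, \aas Store the state of each edge at its first vertex, and call the runs \emph{close} if their states differ at $o(n)$ vertices, in probability. They are close initially. Each execution of step (i), (ii) or (iii), and each generation, is a sweep in the sense of Lemma~\ref{app:sweep}.

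Suppose that the runs are close at the start of one of the steps (i)--(iii), and that their scanning positions differ by $o(n)$. Continue both until the earlier of their two stopping positions. By Lemma~\ref{app:sweep} they are still close. So in the other run, the counter which ends the step is within $o(n)$ of its target. This counter advances by at least one at each move. By Lemma~\ref{lem:phase1} and Chernoff's bound, \aas any $s\geq\sqrt n$ consecutive scans contain $\Omega(s)$ moves. So the other run also stops after $o(n)$ more scans. The number of steps is bounded, and hence the runs are close after Phase~1.

By Lemma~\ref{app:sweep}, they remain close after the start of Phase~2 and after any fixed number $i$ of generations. The later generations change $O(2^{-i}n)$ vertices in expectation, by Lemma~\ref{lem:phase2}. As $i$ is arbitrary, the runs are close after Phase~2. Likewise they remain close for $i$ rounds of Phase~3, and the later rounds colour $O((4/5)^in)$ vertices.
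\end{proof}

\section{First moment calculations}\label{sec:first}

We use the overlap gap method~\cite{GS,RV,Wein,BH}. A stable algorithm traces a path of solutions as the instance is resampled, and we find on this path a configuration which is too unlikely to exist.

The constant $1$ arises as follows. Changing $n/r$ previously unchanged variables, a few at a time, can be done in about $\exp(n(\ln r)/r)$ ways. It exposes the assignment to about $\gamma n(\ln r)/r$ clauses which could not have been violated before. This count is valid only along a short stretch of the path, whereas many stretches are needed to pay for the choice of a starting point. We join short stretches recursively, beginning each just after the \emph{last} visit of the path to a neighbourhood of the preceding ones. The cost of the joins is then negligible.

\subsection{A common setting}\label{sec:setting}

In each problem we have a finite set $\Omega$ with a pseudometric $d\leq r$, and a scale $\nu$. A point $x\in\Omega$ violates a set $F(x)$ of constraints, whose probability $q$ does not depend on $x$.

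For formulas, let $\Omega=\{-1,1\}^n$ and $\nu=n(\ln r)/r$. In $r$-SAT, $q=2^{-r}$ and $d$ is $r/n$ times the Hamming distance. In NAE-SAT, $q=2^{1-r}$ and $d(x,y)$ is $r/n$ times the Hamming distance from $x$ to $\{y,-y\}$.

For colouring we follow only one colour class. Let $n'=\lfloor n/k\rfloor$, and let $\Omega$ be the family of $n'$-subsets of $[n]$. Put $F(x)=x^r$, $d(x,y)=r|x\setminus y|/n'$, $\nu=n'(\ln r)/r$ and $\gamma=50$.

In all three cases, for any fixed $\eps>0$ and all large $r$,
\begin{align}
mq\,&\geq\,(1-\eps)\gamma\nu,\label{eq:mq}\\
\Pr(F(x)\cap F(y))\,&\leq\,2q(1-d(x,y)/r)^r\,\leq\,2qe^{-d(x,y)},\label{eq:overlap}\\
|\{y:d(x,y)\leq\lambda\}|\,&\leq\,e^{3\lambda\nu}\qquad(\lambda\geq1).\label{eq:ball}
\end{align}
The last bound follows from $\sum_{i\leq j}\binom ni\leq(en/j)^j$. For a list $S$ of points, write $F(S)=\bigcup_{x\in S}F(x)$. A point is \emph{good} for an instance if it violates at most $\delta\nu$ of its constraints.

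\subsection{Seeds and chains}\label{sec:chains}

For formulas, fix $\eps\in(0,1/2)$ with $(1-\eps)^4\gamma>1+2\eps$, and a large integer $M$. A \emph{seed} is a list $x_0,\ldots,x_M$ of assignments with the following property. Let $U_i$ be the set of variables on which $x_0,\ldots,x_i$ do not all agree, and let $W_i=U_i\setminus U_{i-1}$. Then
\[ \eps n/r\,\leq\,|W_i|\,\leq\,(\eps+\eps^2)n/r\qquad(1\leq i\leq M). \]
Put $N=M+1$, $\alpha=(1+2\eps)\eps M$ and $g=(1-\eps)\eps M$.

For colouring, a seed is a single point. We put $N=1$, $\alpha=0$, $g=1$ and $\eps=1/100$. In both cases the first point of a seed is its \emph{root}.

\begin{lemma}\label{lem:seed}
For large $r$, at most $e^{\alpha\nu}$ seeds have a given root, and every seed $S$ satisfies $\Pr(F(S))\geq gq$.
\end{lemma}

\begin{proof}
This is trivial for colouring. For formulas, $x_i$ is determined by the earlier points, the set $W_i$, and its values on $U_{i-1}$. Since $|U_{i-1}|\leq2\eps Mn/r$, the number of choices is at most
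\[ (er/\eps)^{(\eps+\eps^2)n/r}\,2^{2\eps Mn/r}\,\leq\,e^{(\eps+2\eps^2)\nu}. \]
Next, a clause in $F(x_i)$ which has a variable in $W_i$ and a variable outside $U_i$ is satisfied by all of $x_0,\ldots,x_{i-1}$. Conditional on lying in $F(x_i)$, a clause has independent uniform variables. So it has this property with probability at least $1-e^{-\eps}-(2\eps M/r)^r\geq(1-\eps)\eps$. Now sum over $i$.
\end{proof}

Let $D=\ln(8N^2)$, $D_j=D+j$ and $\gamma'=(1-\eps)^3\gamma$. We need
\begin{equation}\label{eq:surplus}
\gamma'(g-\tfrac12)\,\geq\,\alpha+6D+10.
\end{equation}
For colouring this holds because $\gamma'>48$ and $6\ln8+10<23$. For formulas, $\gamma'g-\alpha$ is a positive multiple of $M$ while $D=O(\ln M)$, so we can fix $M$ to satisfy~\eqref{eq:surplus}. For colouring we take $\delta=0$. For formulas we fix $\delta>0$ with
\begin{equation}\label{eq:delta}
\delta N\ln(1/\eps)\leq\tfrac14,\qquad3\delta\leq\eps^2,\qquad2\delta(2\eps M+D+2)\leq1.
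\end{equation}
None of these constants depends on $r$.

A \emph{$0$-chain} is a seed. A \emph{$(j+1)$-chain} is a $j$-chain $S$ followed by a $j$-chain $S'$, such that every point of $S'$ is at distance at least $D_j$ from $S$, and the root of $S'$ is at distance at most $D_j+1$ from $S$. Its root is the root of $S$. Thus a $j$-chain has $2^jN$ points.

\begin{lemma}\label{lem:chain}
For fixed $j$ and $r$, the number of $j$-chains with a given root is at most $\exp(2^j(\alpha+3D+6)\nu+o(n))$. Every $j$-chain $S$ satisfies $\Pr(F(S))\geq2^j(g-\frac12)q$.
\end{lemma}

\begin{proof}
Let $n_j$ be the largest number of $j$-chains with a common root. By~\eqref{eq:ball}, we have $n_{j+1}\leq n_j^2\cdot2^jN\cdot e^{3(D_j+1)\nu}$. The first claim follows from Lemma~\ref{lem:seed} and
\begin{equation}\label{eq:sum}
\sum_{i\geq0}2^{-i-1}(D_i+1)\,=\,D+2.
\end{equation}
By~\eqref{eq:overlap}, the two halves of an $(i+1)$-chain satisfy $\Pr(F(S)\cap F(S'))\leq2q(2^iN)^2e^{-D_i}$. Hence, for a $j$-chain $S$,
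\[ \frac{\Pr(F(S))}{2^jq}\,\geq\,g-N^2e^{-D}\sum_{i\geq0}(2/e)^i\,\geq\,g-\frac12.\qedhere \]
\end{proof}

Now let $C_1,C_2,\ldots$ be independent random constraints. Consider a family of $O(n)$ instances, each consisting of the $C_l$ with $l$ in some fixed set of size at least $(1-\eps)m$. These sets may overlap arbitrarily. Call a point \emph{available} if it is good for at least one instance in the family.

\begin{lemma}\label{lem:moment}
Let $j\leq r$, and let $\Sigma\subseteq\Omega$ be a fixed set with $|\Sigma|\leq\exp(2^j(3D+3)\nu)$. For large $n$, the probability that some $j$-chain of available points has its root in $\Sigma$ is at most $e^{-\nu/2}$. Also, a fixed point is available with probability at most $e^{-3\nu/4+o(n)}$.
\end{lemma}

\begin{proof}
Fix a list $S=(x_1,\ldots,x_p)$, and assign to each $x_i$ an instance, with index set $J_i$. Let $X$ be the number of $l$ such that $C_l\in F(x_i)$ for some $i$ with $l\in J_i$. Then $X$ is a sum of independent indicators. The sets $F(x_i)\setminus\bigcup_{i'<i}F(x_{i'})$ are disjoint, so $\E X\geq(1-\eps)m\Pr(F(S))$. If each $x_i$ is good for its instance then $X\leq p\delta\nu$. By Markov's inequality for $\eps^X$, and~\eqref{eq:mq}, this has probability at most
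\[ \eps^{-p\delta\nu}e^{-(1-\eps)\E X}\,\leq\,\exp\Big(\frac{p\nu}{4N}-\gamma'\nu\,\frac{\Pr(F(S))}{q}\Big). \]
There are polynomially many ways to assign the instances. Taking $p=1$ gives the second claim. By Lemma~\ref{lem:chain}, the expected number of chains in the first claim is at most
\[ \exp\big(2^j\nu\big(\alpha+6D+9+\tfrac14-\gamma'(g-\tfrac12)\big)+o(n)\big), \]
and we apply~\eqref{eq:surplus}.
\end{proof}

\subsection{Clusters}\label{sec:clusters}

\begin{proof}[Proof of Theorem~\ref{thm:sat}(b)]
By a \emph{path} we mean a sequence of assignments in which each step changes at most $\eps^2n/r$ variables. Put $R_0=2\eps M$ and $R_{j+1}=2R_j+D_j+1$. We claim that a path from $x_0$ to $z$, with $d(x_0,z)\geq R_j$, contains a $j$-chain with root $x_0$ which lies within distance $R_j$ of $x_0$.

For $j=0$, having chosen $x_0,\ldots,x_{i-1}$, let $x_i$ be the first point of the path which differs from $x_0$ at $\eps n/r$ or more variables outside $U_{i-1}$. Such a point exists for $i\leq M$, since $|U_{i-1}|+\eps n/r\leq2\eps Mn/r$. The steps are small, so we obtain a seed, and $|U_M|\leq R_0n/r$.

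For the inductive step, suppose that $d(x_0,z)\geq R_{j+1}$, and take a $j$-chain $S$ as in the claim. Then $d(z,S)>D_j$. Let $y$ be the point following the last point of the path at distance less than $D_j$ from $S$. Then $d(y,S)\leq D_j+1$, so $d(y,z)\geq R_j$. The part of the path from $y$ to $z$ therefore contains a $j$-chain $S'$ with root $y$, within distance $R_j$ of $y$. This part stays at distance at least $D_j$ from $S$. So $S$ followed by $S'$ is the required chain.

Choose $j$ with $r/\ln r\leq2^j<2r/\ln r$. Then $|\Omega|\leq\exp(2^j\nu)$. By Lemma~\ref{lem:moment}, applied to the single instance $\Phi$, there is \aas no $j$-chain of good points. So any two points on a path of good assignments are at distance less than $R_j$. By~\eqref{eq:sum} and~\eqref{eq:delta}, we have $R_j\leq2^j(2\eps M+D+2)\leq r/(\delta\ln r)$. This proves the result for $r$-SAT. For NAE-SAT, note also that small steps cannot take the Hamming distance from below $n/3$ to above $2n/3$.
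\end{proof}

\subsection{Failure of stable algorithms}\label{sec:hard}

A stable algorithm need not move far from its starting point, so the last argument does not apply directly. Instead we show by induction that its path must leave ever larger neighbourhoods of its own past.

\begin{proof}[Proof of Theorems~\ref{thm:sat}(a) and~\ref{thm:col}(b)]
Suppose that a stable algorithm succeeds with probability bounded away from zero, for infinitely many $n$. We first convert its output into a point $X(\Phi,\omega)\in\Omega$. For formulas, success means that the output is within Hamming distance $\delta n/r$ of a good assignment, and $X$ is a nearest one. For colouring, we pass to a subsequence and fix a colour $a$ such that, with probability bounded away from zero, the output is a colouring with at least $n'$ vertices of colour $a$. We call this event success, and $X$ consists of the first $n'$ such vertices. On failure $X$ is an arbitrary fixed point. Let $p>0$ be a lower bound on the probability of success.

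Call two points \emph{adjacent} if they differ in at most $\eps^2n/r$ variables, for formulas, or if $d\leq1$, for colouring. By~\eqref{eq:delta}, successful outputs at Hamming distance $o(n)$ give adjacent points.

Let $K$ be a large constant. Starting from a random instance $\Phi_0$, form $\Phi_{t+1}$ from $\Phi_t$ by resampling a uniformly chosen constraint $K$ times. Put $x_t=X(\Phi_t,\omega)$, with the same $\omega$ throughout. Define
\[ \tau=\lceil2m/(\eps K)\rceil,\qquad H_0=(N-1)\tau,\qquad H_{j+1}=3H_j+\tau,\qquad H=2H_{r+1}. \]
For large $n$ we have $H\leq Cn/K$, where $C$ depends on $r$ and $c$ but not on $K$.

\medskip\noindent\emph{The good event.}
Let $\mathcal A$ be the event that the algorithm succeeds on all of $\Phi_0,\ldots,\Phi_H$, and that consecutive points $x_t$ are adjacent. We bound its probability by positive correlation, following Huang and Sellke~\cite{HS}. The transition operator of $(\Phi_t,\omega)$ is a power of an average of orthogonal projections, so it is positive semidefinite. Hence the algorithm succeeds on both $\Phi_0$ and $\Phi_1$ with probability at least $p^2$. Let $Q$ be this operator restricted to transitions between successful states with adjacent points. Stability and the triangle inequality give $\langle1,Q1\rangle\geq p^2-o(1)$. Now $Q$ is self-adjoint and $H$ is even. Jensen's inequality for the spectral measure gives
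\[ \Pr(\mathcal A)\,=\,\langle1,Q^H1\rangle\,\geq\,\langle1,Q1\rangle^H\,\geq\,(p^2/2)^{Cn/K}\,\geq\,e^{-\nu/8}, \]
provided that $K$ is large enough.

\medskip\noindent\emph{The bad events.}
Let $\mathcal B$ be the union of the following events, where all times lie in $[0,H]$.
\begin{enumerate}[label=(B\arabic*),itemsep=0pt]
\item In some $\tau$ consecutive steps, more than $\eps m$ positions are never resampled.
\item For some $s$ and some $j\leq r$, there is a $j$-chain whose root is within distance $D_j$ of $x_s$, and each of whose points is good for some $\Phi_t$ with $t\geq s+\tau$.
\item (Formulas only.) For some $s_0,\ldots,s_{M-1}\leq s$, the set $U$ of variables on which $x_{s_0},\ldots,x_{s_{M-1}}$ do not all agree has size at most $2\eps Mn/r$. Moreover, some assignment which is good for $\Phi_{s+\tau}$ differs from $x_{s_0}$ at fewer than $\eps n/r$ variables outside $U$.
\end{enumerate}
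The probability of (B1) is at most $H2^m(1-\eps)^{K\tau}\leq He^{-m}$. Fix $s$. Condition on $\omega$, on $\Phi_0,\ldots,\Phi_s$, and on a choice of all resampled positions for which (B1) fails. Each $\Phi_t$ with $t\geq s+\tau$ then contains at least $(1-\eps)m$ constraints drawn after time $s$. Discarding the other constraints preserves goodness, so Lemma~\ref{lem:moment} applies.

In (B2) the set of possible roots is now fixed, and has size at most $e^{3D_j\nu}\leq\exp(2^j(3D+3)\nu)$. In (B3), for given $s_0,\ldots,s_{M-1}$, the set of possible assignments is fixed, and has size at most $2^{2\eps Mn/r}(er/\eps)^{\eps n/r}\leq e^{\nu/2}$. There are polynomially many choices of times. Hence $\Pr(\mathcal B)\leq e^{-\nu/4+o(n)}$, and for large $n$ there is an outcome in $\mathcal A\setminus\mathcal B$. Fix one.

\medskip\noindent\emph{The contradiction.}
We claim that, for $j\leq r+1$ and $s\leq H-H_j$, the points $x_s,\ldots,x_{s+H_j}$ contain a $j$-chain with root $x_s$.

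For $j=0$ this is trivial for colouring. For formulas, select the points of a seed along the path from $x_s$, as in Section~\ref{sec:clusters}. Since (B3) fails, the $i$th selection is made by time $s+i\tau$.

Assume the claim for some $j\leq r$, and let $s\leq H-H_{j+1}$. Take a $j$-chain $S$ with root $x_s$ from the time interval $[s,s+H_j]$. Every $x_t$ with
\[ s+H_j+\tau\,\leq\,t\,\leq\,s+2H_j+\tau \]
is the root of a $j$-chain from $[t,t+H_j]$. Since (B2) fails, each such $x_t$ is at distance more than $D_j$ from $S$. Let $t'-1$ be the last time in $[s,s+H_j+\tau]$ at which the path is at distance less than $D_j$ from $S$. Then $t'\leq s+H_j+\tau$ and $d(x_{t'},S)\leq D_j+1$. Also, the path stays at distance at least $D_j$ from $S$ throughout $[t',t'+H_j]$. This interval contains a $j$-chain $S'$ with root $x_{t'}$. So $S$ followed by $S'$ is a $(j+1)$-chain, which proves the claim.

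In particular there is an $(r+1)$-chain. It contains two points at distance at least $D_r>r$, which is impossible.
\end{proof}

\section{Appendix: Technical lemmas}\label{sec:app}

\begin{lemma}\label{app:poisson}
Let $\ell$ be large. If $t\geq\lambda\geq1/(2\ell)$ and $I(t,\lambda)\leq\ell$, then
\[ \Pr(\Po(\lambda)\geq t)\,\geq\,\exp\big(-I(t,\lambda)-O(\sqrt\ell)\big). \]
\end{lemma}

\begin{proof}
For an integer $j\geq t$, Stirling's formula gives $\Pr(\Po(\lambda)=j)\geq e^{-I(j,\lambda)}/(e\sqrt j)$, and convexity gives $I(j,\lambda)\leq I(t,\lambda)+(j-t)\ln(j/\lambda)$. If $t\leq\ell^2$, take $j=\lceil t\rceil$. Otherwise, $I(t,\lambda)\geq(t-\lambda)^2/(2t)$ implies that $t-\lambda\leq\sqrt{2t\ell}$. Then $(j-t)\ln(j/\lambda)=O(\sqrt\ell)$ for all $j\in[t,t+\sqrt t]$, and we sum over these $j$.
\end{proof}

\begin{lemma}\label{app:expand}
If $c=e^{O(r)}$ and $r$ is large, then \aas any $t\leq n/r^2$ edges of $G$ together contain at least $9rt/10$ distinct vertices.
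\end{lemma}

\begin{proof}
Expose the entries of $t$ given edges in order. Each repeats an earlier entry with conditional probability at most $rt/n\leq1/r$. So the probability that the statement fails for $t$ is at most
\[ \binom mt2^{rt}\Big(\frac{rt}{n}\Big)^{rt/10}\,\leq\,\Big(ecr\,2^r\Big(\frac{rt}{n}\Big)^{r/10-1}\Big)^t\,\leq\,\Big(\frac{rt}{n}\Big)^t. \]
The sum over $1\leq t\leq n/r^2$ tends to zero.
\end{proof}

Let the vertices of a hypergraph carry states. A \emph{sweep} visits the vertices in increasing order. At each vertex $v$ it follows an instruction, possibly empty, which reads and changes states only within distance $2$ of $v$.

\begin{lemma}\label{app:sweep}
Fix $r$ and $c$, and let $G'$ be $G\in\calG^*(n,r,cn)$ with one edge resampled. For each $\eta>0$ there is $\eta'>0$ such that, for large $n$, the hypergraph $G\cup G'$ has the following property with probability at least $1-\eta$. Any two sweeps whose initial states and instructions differ at no more than $\eta'n$ vertices end in states which differ at no more than $\eta n$ vertices. The same holds for parallel updates of any fixed radius.
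\end{lemma}

\begin{proof}
The size of a ball of fixed radius $\rho$ has bounded second moment. So, by the Cauchy--Schwarz and Markov inequalities, with probability close to $1$ every set of $\eta'n$ vertices has a $\rho$-neighbourhood of size $O(\sqrt{\eta'}\,n)$. This proves the statement about parallel updates.

It suffices to treat a sweep confined to an interval $J$ of at most $n/K$ vertices, where $K$ is a large constant, and then to apply the result a bounded number of times. Link two vertices of $J$ if their distance is at most $4$. The final state of a vertex $w$ depends only on its initial state and on the states and instructions within distance $2$ of the linked component, if any, which comes within distance $2$ of $w$.

For a uniformly random $w$, a ball of fixed radius converges in distribution to a ball in the Poisson Galton--Watson hypertree. In the limit, vertices lie in $J$ independently with probability at most $1/K$. If the component reaches distance $\rho$ from $w$, then the hypertree has a path of length $\rho$ from $w$ whose vertices are all within distance $2$ of $J$. The balls of radius $2$ about every fifth vertex of the path are disjoint, and have expected size at most some $C=C(r,c)$. So the expected number of such paths is at most $(r^2c)^\rho(C/K)^{\lfloor\rho/5\rfloor}$. For large $K$, this tends to zero as $\rho\to\infty$.

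We can therefore choose $\rho$ so that, with probability at least $1-\eta/2$, the final states of all but $\eta n/2$ vertices are determined within distance $\rho+2$. The first paragraph now completes the proof.
\end{proof}

\end{document}
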